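\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\m}{\operatorname{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}

\title{An effective irrationality measure for the Mahler measure of
$1+x+y$, and some related constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an effective linear independence measure for the numbers $1$,
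$\pi\sqrt3$ and $L(2,\chi_{-3})$. It follows that Smyth's Mahler measure
$\m(1+x+y)$ is irrational, with irrationality exponent at most $136$. The
same bound holds for $L(2,\chi_{-3})$. The proof uses Hankel determinants
whose entries are inverse binomial sums.
\end{abstract}

\section{Introduction}

The subject of this paper is the arithmetic nature of the integral
\begin{equation*}
\m(1+x+y)=\int_0^1\!\!\int_0^1
\log\left|1+e^{2\pi i\theta_1}+e^{2\pi i\theta_2}\right|
\dd\theta_1\dd\theta_2=0.3230659\dots
\end{equation*}
This is the simplest Mahler measure which does not reduce to one variable.
Let $\chi=\chi_{-3}$ be the non-trivial character modulo $3$. Smyth
\cite{Sm} showed that
\begin{equation}\label{smyth}
\m(1+x+y)=\frac{3\sqrt3}{4\pi}L(2,\chi)=L'(-1,\chi).
\end{equation}
Many formulas of this kind have been found since. Rogers \cite{Ro} obtained
a collection of them from the arcsine and arctangent integrals, and related
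several to sums with central binomial coefficients in the denominator. Such
a formula identifies a Mahler measure with a special constant, but it does
not tell us whether that constant is rational. For Eq.~\eqref{smyth} this
question stayed open for more than forty years.

We will use binomial sums of the type studied in \cite{Ro} to answer it in
a quantitative form. Our main result is the following.

\begin{theorem}\label{main}
There is an effectively computable constant $C>0$ such that
\begin{equation}\label{main inequality}
\left|r_0+r_1\pi\sqrt3+r_2L(2,\chi)\right|
\ge C\max\left(|r_1|,|r_2|\right)^{-135}
\end{equation}
for all integers $r_0,r_1,r_2$ with $(r_1,r_2)\ne(0,0)$. In particular,
$1$, $L(1,\chi)$ and $L(2,\chi)$ are linearly independent over $\Q$.
\end{theorem}

As a first example, there is an effective $C'>0$ such that every fraction
$r/q$ with $q\ge1$ satisfies
\begin{equation}\label{measure for m}
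\left|\m(1+x+y)-\frac rq\right|\ge\frac{C'}{q^{136}}.
\end{equation}
Thus $\m(1+x+y)$ is neither rational nor a Liouville number. The same
conclusion holds for the spanning tree constant of the triangular lattice,
and for the volume of the figure-eight knot complement divided by $\pi$.
As a second example, we have
\begin{equation}\label{measure for L}
\left|L(2,\chi)-\frac rq\right|\ge\frac{C'}{q^{136}}.
\end{equation}

The closest earlier result is due to Calegari, Dimitrov and Tang
\cite{CDT1}, who proved that $1$, $\pi^2$ and $L(2,\chi)$ are linearly
independent over $\Q$. Later they bounded the irrationality exponent of
$L(2,\chi)$ by $24781$ \cite{CDT2}. Their theorem does not apply to
Eq.~\eqref{smyth}, which compares $L(2,\chi)$ with $\pi\sqrt3$. In three
variables, the irrationality of $\m(1+x+y+z)=\frac{7}{2\pi^2}\zeta(3)$
follows from recent work of Q.~Tang \cite{Ta}.

In December 2026, general theorems on periods were announced by OpenAI
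\cite{OA}, and Goel \cite{Go} announced Grothendieck's period conjecture
for mixed Tate motives over number fields. We know of these preprints only
through their citation in \cite{Jo}. If confirmed, they would make $\pi$
and $L(2,\chi)$ algebraically independent, and so they would contain the
last sentence of Theorem \ref{main}. Our proof makes no use of them. The
period conjecture is a qualitative statement, and it does not supply
Eq.~\eqref{main inequality} or Eq.~\eqref{measure for m}. To our knowledge,
no finite bound for the irrationality exponent of $\m(1+x+y)$ has been
given before.

\section{Preliminaries: An outline of the argument, and two binomial sums}
\label{prelim}

We will attach a sequence of rational Hankel determinants to each linear
form in Eq.~\eqref{main inequality}. Section \ref{nonvanishing section}
shows that many of these determinants are non-zero, and Section
\ref{padic section} bounds them from below, one prime at a time. Section
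\ref{real section} bounds them from above when the linear form is very
small. The two bounds turn out to be incompatible.

This plan is the determinant method which Fauzan \cite{Fa} used for
$\zeta(5)$, following work of Zudilin \cite{Zu} and Brown \cite{Br}. From
Lai's paper \cite{La} we borrow the idea of combining two consecutive
derivatives into one functional, and also the treatment of residue classes
by the Cauchy--Binet formula. Davidson \cite{Da} has used a Pearson
equation to prove non-vanishing. The new ingredient here is a
hypergeometric weight, which replaces the rational functions of
\cite{Fa,La}, together with the finite formula in Proposition
\ref{finite formula} that controls its denominators.

We write $(x)_k=x(x+1)\cdots(x+k-1)$, $x_+=\max(x,0)$, and
$D_k=\operatorname{lcm}(1,\dots,k)$, with $D_0=1$. The $p$-adic valuation
is $v_p$, and $\Zp$ is the ring of rational numbers with $v_p\ge0$. The
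weight is built from the beta integral
\begin{equation}\label{beta}
B(t)=\int_0^1\left(u(1-u)\right)^t\dd u
=\frac{\Gamma(t+1)^2}{\Gamma(2t+2)}
=\frac{\sqrt\pi\,\Gamma(t+1)}{2\cdot4^t\,\Gamma\left(t+\frac32\right)},
\end{equation}
continued to the complex plane. At an integer $k\ge0$ we have
$1/B(k)=(2k+1)\binom{2k}{k}$. Expanding $(1-u)^k$ in the integral shows that
\begin{equation}\label{B denominators}
B(k)\in D_{2k+1}^{-1}\Z,\qquad B'(k)\in D_{2k+1}^{-2}\Z.
\end{equation}
The next two evaluations are classical.

\begin{lemma}\label{two sums}
We have
\begin{equation*}
\sum_{k=0}^\infty B(k)=\frac{2\pi}{3\sqrt3},\qquad
\sum_{k=0}^\infty B'(k)=-3L(2,\chi).
\end{equation*}
\end{lemma}
\begin{proof}
Summing under the integral sign, and using the symmetry $u\to1-u$, the two
series become
\begin{equation*}
\int_0^1\frac{\mathrm{d}u}{1-u+u^2},\qquad
2\int_0^1\frac{\log u}{1-u+u^2}\dd u.
\end{equation*}
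The first integral is elementary. For the second, substitute
$\frac1{1-u+u^2}=\sum_{k\ge1}\left(\chi(k)+2\chi(k/2)\right)u^{k-1}$,
where $\chi(k/2)=0$ for odd $k$. This gives $-2(1+\frac12)L(2,\chi)$.
\end{proof}

From now on fix integers $a,b,c$ with $(a,b)\ne(0,0)$, and put
\begin{equation}\label{delta}
\delta=\frac{2\pi}{3\sqrt3}\,a-3L(2,\chi)\,b-c,\qquad
H=\max(|a|,|b|),\qquad \cD f=af+bf'.
\end{equation}
Our task is to bound $|\delta|$ from below. Every implied constant in this
paper is effective, and independent of $a,b,c$.

Consider the functions $f=BR$, where $R=P(t)/(t+\frac32)_J$ for some
$J\ge0$ and $P\in\Q[t]$. By Eq.~\eqref{beta}, the only singularities of $f$
are simple poles at negative integers. Moreover $f$ vanishes at the
half-integers $t\le-J-\frac32$, and both $f$ and $f'$ decay exponentially
as $t\to+\infty$. The shift $\sigma f(t)=f(t+1)$ preserves this class of
functions, because
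\begin{equation}\label{shift}
\frac{\sigma^jB}{B}=\frac{(t+1)_j}{4^j\left(t+\frac32\right)_j}.
\end{equation}

\begin{definition}
For $f=BR$ as above, let
\begin{equation*}
\cL(f)=\sum_{k=0}^\infty\cD f(k)
-\frac{\sqrt3\,\delta}{2\pi}\sum_{t\in\frac12+\Z}f(t).
\end{equation*}
\end{definition}

Since $B(k-\frac12)=\pi\binom{2k}{k}16^{-k}$, the sum of $B$ over the
half-integers is $2\pi/\sqrt3$. Lemma \ref{two sums} and telescoping
therefore give
\begin{equation}\label{two rules}
\cL(B)=c,\qquad \cL(\sigma^jf)=\cL(f)-\sum_{k=0}^{j-1}\cD f(k).
\end{equation}
By Eq.~\eqref{B denominators}, it follows that
\begin{equation}\label{shifted B}
\cL(\sigma^jB)\in D_{2j}^{-2}\Z.
\end{equation}

\begin{proposition}\label{finite formula}
Let $J,d\ge0$ be integers. There are numbers $u_k\in\Z$ and
$u_k'\in D_{2J+2d}^{-2}\Z$ such that
\begin{equation}\label{finite equation}
3^d\cL(BR)=\sum_{k=0}^{d-1}u_k\,\cD(BR)(k)
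+\sum_{k=0}^{J+d}u_k'\binom{2k}{k}R(-k-1)
\end{equation}
for every $R=P(t)/(t+\frac32)_J$ with $P\in\Q[t]$ and $\deg P\le J+d$.
In particular, $\cL$ takes rational values.
\end{proposition}
\begin{proof}
By Eq.~\eqref{shift},
\begin{equation*}
(4\sigma-1)(BR)=B(t)\left(\frac{t+1}{t+\frac32}R(t+1)-R(t)\right).
\end{equation*}
This operation raises $J$ by one, and lowers the degree of the rational
function by at least one. After $d$ steps we reach a rational function of
degree at most zero with denominator $(t+\frac32)_{J+d}$. The functions in
Eq.~\eqref{shift} with $0\le j\le J+d$ form a basis for these, since each
has a pole which the earlier ones lack. Hence
\begin{equation}\label{reduction}
(4\sigma-1)^d(BR)=\sum_{j=0}^{J+d}\gamma_j\,\sigma^jB,\qquad\gamma_j\in\Q.
\end{equation}
The residue of $B$ at $t=-k-1$ is $2\binom{2k}{k}$, and
$\sum_k\binom{2k}{k}z^k=(1-4z)^{-1/2}$. Comparing residues in
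Eq.~\eqref{reduction} gives the power series identity
\begin{equation*}
\sum_{j=0}^{J+d}\gamma_jz^j
=(4z-1)^d\sqrt{1-4z}\,\sum_{k=0}^\infty\binom{2k}{k}R(-k-1)z^k.
\end{equation*}
Now $\sqrt{1-4z}\in\Z[[z]]$, so $\gamma_j$ is a combination of the numbers
$\binom{2k}{k}R(-k-1)$, $k\le j$, with integer coefficients independent of
$R$. To finish, apply $\cL$ to Eq.~\eqref{reduction}, using
Eq.~\eqref{two rules} on the left and Eq.~\eqref{shifted B} on the right.
\end{proof}

For large primes we will also need an integrality statement.

\begin{lemma}\label{integrality}
Let $p\ge5$ be prime. If $0\le J\le\frac{p-1}2$ and $P\in\Zp[t]$, then
$\cL\left(BP/(t+\frac32)_J\right)\in\Zp$.
\end{lemma}
\begin{proof}
We use induction on $J$. For $J=0$, let
$f=(4t+2)t^jB(t)=2t^j\,\Gamma(t+1)^2/\Gamma(2t+1)$. Then $\cD f(0)$ equals
$2a$, $2b$ or $0$, and
\begin{equation*}
f-\sigma f=\left((4t+2)t^j-(t+1)^{j+1}\right)B.
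\end{equation*}
The polynomial on the right has degree $j+1$ and leading coefficient $3$.
Thus Eq.~\eqref{two rules} shows recursively that
$\cL(t^jB)\in\Z[\frac13]$ for all $j\ge0$.

Suppose that $J\ge1$. At $t=-J-\frac12$ the polynomial $(t+1)_J$ takes the
value $\pm(\frac12)_J$, which is a unit of $\Zp$. By Eq.~\eqref{shift}, we
can replace $J$ with $J-1$ after subtracting a $\Zp$-multiple of
$\sigma^JB$. Since $2J<p$, Eq.~\eqref{shifted B} completes the induction.
\end{proof}

\section{A family of Hankel determinants, and a non-vanishing theorem}
\label{nonvanishing section}

In this section we will define our determinants, prove that they are often
non-zero, and choose their parameters.

\begin{definition}
For positive integers $N$ and $K$, let
\begin{equation*}
W(t)=\frac{(t+1)_N^3}{\left(t+\frac32\right)_K},\qquad
T(t)=B(t)W(t)=\frac{\sqrt\pi\,\Gamma(t+N+1)^3}
{2\cdot4^t\,\Gamma(t+1)^2\,\Gamma\left(t+K+\frac32\right)}.
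\end{equation*}
Put $\Lambda(P)=\cL(TP)$ for $P\in\Q[t]$, and define
\begin{equation*}
\Delta_h=\det\left(\Lambda(t^{i+j})\right)_{0\le i,j<h}\in\Q,
\qquad\Delta_0=1.
\end{equation*}
\end{definition}

\begin{theorem}\label{nonvanishing}
The sequence $\Delta_0,\Delta_1,\Delta_2,\dots$ does not contain three
consecutive zeros.
\end{theorem}
\begin{proof}
First we check that $\Lambda\ne0$. The function
\begin{equation*}
\sum_{k=0}^\infty\left(\cD T(k)+bxT(k)\right)e^{kx}
-\frac{\sqrt3\,\delta}{2\pi}\sum_{t\in\frac12+\Z}T(t)e^{tx}
\end{equation*}
is analytic for $\operatorname{Re}x<\log4$, and its derivatives at $x=0$
are the numbers $\Lambda(t^j)$. If it vanished identically, then its
leading terms as $x\to-\infty$ would give $\delta=0$, then $b=0$, and then
$a=0$. Here we use $T(-K-\frac12)\ne0$ and $T(0)\ne0$.

Next let $A_0(t)=4t^2(t+K+\frac12)$ and $A_1(t)=(t+N+1)^3$, so that
$\sigma(A_0T)=A_1T$. The function $A_0TP$ has a double zero at the origin.
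Hence Eq.~\eqref{two rules} gives the Pearson equation
\begin{equation}\label{pearson}
\Lambda\left(A_0(t)P(t)\right)=\Lambda\left(A_1(t)P(t+1)\right).
\end{equation}

If the theorem fails, there is an $m\ge0$ with $\Delta_m\ne0$ and
$\Delta_{m+1}=\Delta_{m+2}=\Delta_{m+3}=0$. Let $Q$ be the monic polynomial
of degree $m$ with $\Lambda(Qt^j)=0$ for $j<m$. If $j=m+i$ is the first
exponent with $\Lambda(Qt^j)\ne0$, then $\Delta_{m+i+1}\ne0$. Indeed, the
Gram matrix of $1,\dots,t^{m-1},Q,\dots,t^iQ$ has two diagonal blocks, and
the second is anti-triangular with non-zero anti-diagonal. Therefore
$\Lambda(Qt^j)=0$ for $j\le m+2$.

Taking $P=Q(t)Q(t-1)t^j$ in Eq.~\eqref{pearson}, we find that
\begin{equation*}
\Lambda\left(Q(t)\left[A_0(t)Q(t-1)t^j-A_1(t)Q(t+1)(t+1)^j\right]\right)=0.
\end{equation*}
The bracket has degree exactly $m+3+j$. By induction, $\Lambda$ vanishes on
all multiples of $Q$. Since $\Delta_m\ne0$, any polynomial whose multiples
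are all annihilated by $\Lambda$ is divisible by $Q$. Replacing $P$ by
$Q(t)P(t)$, and then by $Q(t-1)P(t)$, in Eq.~\eqref{pearson}, we conclude
that
\begin{equation*}
Q(t)\mid A_1(t)Q(t+1),\qquad Q(t)\mid A_0(t)Q(t-1).
\end{equation*}
As $\Lambda\ne0$, the polynomial $Q$ has a root. Among the roots in one
class modulo $\Z$, let $t_-$ be the leftmost and $t_+$ the rightmost. Then
$A_1(t_+)=0$ and $A_0(t_-)=0$. The first equation gives $t_+=-N-1$. Thus
$t_-$ is an integer, and the second equation gives $t_-=0$. This
contradicts $t_-\le t_+$.
\end{proof}

The following parameters are chosen so that the extremal problem of Section
\ref{real section} has an explicit solution. Let
\begin{equation*}
q_1=\frac{11}{20},\qquad q_2=\frac{25}{16},\qquad
q_3=\frac{4q_1^3}{q_2^2}=0.2725888,\qquad s=q_2+\frac1{q_2}=2.2025,
\end{equation*}
and define the rational numbers
\begin{align*}
\nu&=q_1+q_1^{-1}-s=0.165681\dots,&
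\theta&=\kappa-3\nu=1.241572\dots,\\
\kappa&=q_3+q_3^{-1}-s=1.738618\dots,&
\lambda&=\eta(\eta-\theta)=0.884308\dots,\\
\eta&=2q_2+q_3-3q_1=1.7475888.
\end{align*}
Throughout Sections \ref{padic section} and \ref{real section} we assume
that $n$ is a large real number, and that the integers $h,N,K$ satisfy
\begin{equation}\label{sizes}
h=\eta n,\qquad|N-\nu n|\le5,\qquad|K-\kappa n|\le5.
\end{equation}

\section{A lower bound for $\Delta_h$ using $p$-adic valuations}
\label{padic section}

We will estimate $v_p(\Delta_h)$ in three ranges of $p$. Theorem
\ref{lower bound} then collects the results.

\begin{lemma}\label{small primes}
Let $\epsilon_2=2\kappa\eta$, $\epsilon_3=-(\eta-\theta/2)^2$, and
$\epsilon_p=0$ for $p\ge5$. If $p\le5\sqrt n$, then
\begin{equation*}
v_p(\Delta_h)\ge\frac{\lambda n^2}{p-1}+\epsilon_pn^2
-O\left(\frac{n\log n}{\log p}\right).
\end{equation*}
\end{lemma}
\begin{proof}
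Let $P_{ij}=\binom ti\binom tj$. A triangular change of basis gives
\begin{equation*}
\Delta_h=\det\left(\Lambda(P_{ij})\right)_{0\le i,j<h}\prod_{i<h}i!^2,
\end{equation*}
and the product has valuation $\frac{h^2}{p-1}-O(n\log n/\log p)$. We apply
Eq.~\eqref{finite equation} to $R=WP_{ij}$, with $J=K$ and
$d=(i+j+3N-K)_+$. Only integers of size $O(n)$ occur as arguments.

At these integers $P_{ij}$ is integral. So is $D_{2h}P_{ij}'$, because
differentiation acts on polynomials as
$\sum_{l\ge1}(-1)^{l-1}(\sigma-1)^l/l$. The numbers $u_k'$, and the values
of $B$, $B'$ and $W'/W$ at $k\ge0$, have valuation at least
$-O(\log n/\log p)$. Counting multiples of the powers of $p$ among the
factors of $W$, we get
\begin{equation*}
v_p(W(k))\ge\frac{3N-K}{p-1}-O\left(\frac{\log n}{\log p}\right)
\end{equation*}
for odd $p$ and integers $k=O(n)$ of either sign. For $p=2$ we may add $2K$
to the right-hand side, since $(k+\frac32)_K$ has valuation $-K$.

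The same bounds therefore hold for $3^d\Lambda(P_{ij})$, which proves the
lemma when $p\ne3$. For $p=3$, notice that $d\le d_i+d_j$, where
$d_i=\left(i-\frac{K-3N}2\right)_+$. The additional loss in the determinant
is at most $2\sum_{i<h}d_i=(\eta-\theta/2)^2n^2+O(n)$.
\end{proof}

For larger primes we separate the terms of Eq.~\eqref{finite equation} into
residue classes. The relevant valuations are described by a function of
period $p$ on the integers,
\begin{equation}\label{w}
w(r)=3\left\lfloor\frac{r+N}p\right\rfloor
-2\left\lfloor\frac rp\right\rfloor
-\left\lfloor\frac{r+K+\frac{p+1}2}p\right\rfloor.
\end{equation}

\begin{lemma}\label{classes}
Let $p>5\sqrt n$. On polynomials of degree at most $5K$ there is a
decomposition $\Lambda=\sum_{r\bmod p}\Lambda_r$ into $\Q$-valued linear
functionals, such that
\begin{equation*}
P(r+pt)\in p^m\Zp[t]\quad\text{implies}\quad
v_p\left(\Lambda_r(P)\right)\ge m+w(r)-1.
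\end{equation*}
\end{lemma}
\begin{proof}
Use Eq.~\eqref{finite equation} with $R=WP$, $J=K$ and $d=5K$. Let
$\Lambda_r$ collect the terms in which $P$ or $P'$ is evaluated at an
integer congruent to $r$. At such an integer, $P$ has valuation at least
$m$ and $P'$ has valuation at least $m-1$. Since $p^2>12K$, no factor below
is divisible by $p^2$, and $v_p(u_k')\ge-2$.

Put $e(j)=\left\lfloor(j+\frac{p+1}2)/p\right\rfloor$. In our range
$e(j)-e(j-1)=v_p(j+\frac12)$, and $e(0)=e(-1)=0$. For $0\le k<5K$ we have
\begin{equation*}
T(k)=\frac{(k+N)!^3}{4^k\,k!^2\left(\frac32\right)_{k+K}},
\end{equation*}
so $v_p(T(k))=w(k)$. The logarithmic derivative
\begin{equation*}
\frac{T'(k)}{T(k)}=-\sum_{j=k+1}^{2k+1}\frac2j+\sum_{j=1}^N\frac3{k+j}
-\sum_{j=1}^K\frac2{2k+2j+1}
\end{equation*}
has valuation at least $-1$. This deals with the first sum in
Eq.~\eqref{finite equation}.

In the second sum let $r=-k-1$. The term vanishes if $k<N$. Otherwise
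\begin{equation*}
\binom{2k}kW(r)=\pm\frac{4^k\,k!^2\left(\frac12\right)_k}
{(k-N)!^3\left(r+\frac32\right)_K}.
\end{equation*}
The valuations of $k!$, $(k-N)!$, $(\frac12)_k$ and $(r+\frac32)_K$ are, in
order,
\begin{equation*}
-1-\left\lfloor\frac rp\right\rfloor,\qquad
-1-\left\lfloor\frac{r+N}p\right\rfloor,\qquad-e(r),\qquad e(r+K)-e(r).
\end{equation*}
Thus $\binom{2k}kW(r)$ has valuation $w(r)+1$, and multiplication by $u_k'$
lowers this by at most two.
\end{proof}

\begin{lemma}\label{medium primes}
Let $p>5\sqrt n$, and let $\rho$ be the fractional part of $N/p$. Then
\begin{equation*}
v_p(\Delta_h)\ge\frac{\lambda n^2}p-\frac52\eta n-2p\rho(1-\rho)
-O\left(\frac np\right).
\end{equation*}
\end{lemma}
\begin{proof}
For $0\le r<p$ let $G_r=\left(\Lambda_r((t-r)^{i+j})\right)_{0\le i,j<h}$.
Expanding $t^i$ in powers of $t-r$ expresses our Hankel matrix as
$Y^{\mathsf T}GY$, where $Y$ is an integer matrix and $G$ is block diagonal
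with blocks $G_r$. A non-zero minor of $G$ uses the same number $k_r$ of
rows and columns from each $G_r$. By Lemma \ref{classes}, the $(i,j)$ entry
of $G_r$ has valuation at least $i+j+w(r)-1$. The Cauchy--Binet formula now
gives
\begin{equation}\label{allocation}
v_p(\Delta_h)\ge\min\sum_{r=0}^{p-1}k_r\left(k_r+w(r)-2\right),
\end{equation}
where the minimum is over integers $k_r\ge0$ with sum $h$.

We have $\sum_rw(r)=3N-K-\frac{p+1}2$, and therefore
\begin{equation*}
\begin{split}
\sum_rk_r\left(k_r+w(r)\right)
=&\ \frac hp\left(h+3N-K-\frac{p+1}2\right)\\
&+\frac1p\sum_{r<r'}(k_r-k_{r'})\left(k_r-k_{r'}+w(r)-w(r')\right).
\end{split}
\end{equation*}
On $0\le r<p$ the middle term of Eq.~\eqref{w} vanishes, and each of the
other two floor functions increases at most once. If the first floor
function has the same value at $r$ and $r'$, then $|w(r)-w(r')|\le1$, and
the summand is non-negative. For the remaining $p^2\rho(1-\rho)$ pairs,
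$|w(r)-w(r')|$ is $2$ or $3$, and the summand is at least $-2$. Inserting
this into Eq.~\eqref{allocation} proves the lemma.
\end{proof}

When $p$ is comparable with $K$, Lemma \ref{integrality} leads to a better
estimate.

\begin{lemma}\label{large primes}
Let $p>\frac7{10}n$, and let $M=K-\frac{p-1}2$. Then
\begin{equation*}
v_p(\Delta_h)\ge-3(M-N)_++2\min\left(N,(M-p)_+\right).
\end{equation*}
\end{lemma}
\begin{proof}
If $M\le0$, then every entry is $p$-integral by Lemma \ref{integrality}.
Suppose that $M\ge1$. Our parameters satisfy $N<p$, $M<h$ and $M<2p$. Let
\begin{equation*}
E(t)=\frac{\left(t+\frac32\right)_K}{\left(t+\frac32\right)_{(p-1)/2}}
=\prod_{j=1}^M\left(t+j+\frac p2\right).
\end{equation*}
By Lemma \ref{integrality}, $\Lambda$ maps $E\,\Zp[t]$ into $\Zp$. For
$1\le x\le p$, let $E_x$ be the product of the factors with
$j\equiv x\pmod p$, and let $m_x\le2$ be its degree. Eq.~\eqref{w} gives
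\begin{equation*}
w(-x)=\begin{cases}2-m_x,&x\le N,\\-1-m_x,&x>N.\end{cases}
\end{equation*}

The monic polynomials $E_x$ are pairwise coprime modulo $p$. Hence
\begin{equation*}
\frac E{E_x}(t+x)^i\quad(1\le x\le p,\ 0\le i<m_x),\qquad
t^iE\quad(0\le i<h-M)
\end{equation*}
form a $\Zp$-basis for the polynomials of degree less than $h$, and we may
compute $v_p(\Delta_h)$ in this basis. A product of two basis elements is
divisible by $E$ unless it has the form $P=(E/E_x)^2(t+x)^{i+j}$.

To estimate $\Lambda(P)$, let $\Pi=\prod_{y\ne x}(t+y)^2$, where
$1\le y\le p$. Choose $V\in\Zp[t]$ of degree less than $m_x$ with
$\Pi V\equiv1\pmod{E_x}$. Then $P\Pi V\equiv P\pmod E$, and
$\deg(P\Pi V)\le5K$. Apply Lemma \ref{classes} to $P\Pi V$. In a class $-y$
with $y\ne x$ we can take $m=2m_y+2$, so that class gives a $p$-integral
contribution. In the class $-x$ we can take $m=i+j$. It follows that
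\begin{equation*}
v_p(\Lambda(P))\ge\min\left(0,i+j+w(-x)-1\right).
\end{equation*}

Assign the weight $\frac12\min(0,2i+w(-x)-1)$ to the basis element indexed
by $(x,i)$, and weight zero to the multiples of $E$. The valuation of each
entry is at least the sum of its row and column weights. Therefore
\begin{equation*}
v_p(\Delta_h)\ge\sum_{x=1}^p\sum_{i<m_x}\min\left(0,2i+w(-x)-1\right).
\end{equation*}
For $m_x=0,1,2$, the inner sum equals $0,-3,-6$ when $x>N$, and $0,0,-1$
when $x\le N$. The total is $-3M+3\min(N,M)+2\min(N,(M-p)_+)$, as claimed.
\end{proof}

\begin{theorem}\label{lower bound}
If $n$ is sufficiently large and $\Delta_h\ne0$, then
\begin{equation*}
\log|\Delta_h|\ge\lambda n^2\log n-5.5247\,n^2.
\end{equation*}
\end{theorem}
\begin{proof}
We have $\log|\Delta_h|=\sum_pv_p(\Delta_h)\log p$. Put $x_0=\frac7{10}$.
Use Lemma \ref{small primes} for $p\le5\sqrt n$, Lemma \ref{medium primes}
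for $5\sqrt n<p\le x_0n$, and Lemma \ref{large primes} for $p>x_0n$. The
error terms contribute $O(n^{3/2})$, and so does replacing $\lambda n^2/p$
by $\lambda n^2/(p-1)$ in the middle range.

The prime number theorem gives
\begin{equation*}
\sum_{p\le X}\frac{\log p}{p-1}=\log X-\gamma+o(1),
\end{equation*}
where $\gamma$ is Euler's constant. It also converts the other sums into
integrals with respect to $x=p/n$, with effective errors. Writing
$\{\cdot\}$ for the fractional part, the integrals that we need are
\begin{align*}
\int_0^{x_0}2x\left\{\frac\nu x\right\}
\left(1-\left\{\frac\nu x\right\}\right)\mathrm{d}x
&\le\int_0^\nu\frac x2\dd x
+\int_\nu^{x_0}2\nu\left(1-\frac\nu x\right)\mathrm{d}x,\\
\int_{x_0}^\infty3\left(\kappa-\nu-\frac x2\right)_+\mathrm{d}x
&=3\left(\kappa-\nu-\frac{x_0}2\right)^2,\\
\int_{x_0}^\infty2\min\left(\nu,\left(\kappa-\frac{3x}2\right)_+\right)
\mathrm{d}x&=2\nu\left(\frac{2\kappa-\nu}3-x_0\right).
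\end{align*}
Thus $\log|\Delta_h|\ge\lambda n^2\log n+\Phi n^2-o(n^2)$, where
\begin{equation*}
\begin{split}
\Phi=&\ \lambda(\log x_0-\gamma)+2\kappa\eta\log2
-\left(\eta-\frac\theta2\right)^2\log3-\frac52\eta x_0\\
&-\left(\frac{\nu^2}4+2\nu(x_0-\nu)-2\nu^2\log\frac{x_0}\nu\right)\\
&-3\left(\kappa-\nu-\frac{x_0}2\right)^2
+2\nu\left(\frac{2\kappa-\nu}3-x_0\right).
\end{split}
\end{equation*}
To within $10^{-5}$, the seven terms are
\begin{equation*}
-0.82585,\quad4.21210,\quad-1.39489,\quad-3.05828,\quad
-0.10480,\quad-4.48672,\quad0.13382.
\end{equation*}
These add up to $-5.52462$, so $\Phi>-5.5247$.
\end{proof}

\section{A closed form for a logarithmic energy, and an upper bound for
$\Delta_h$}\label{real section}

The functional $\Lambda$ only involves the value and the first derivative
of a polynomial at each integer. When we expand $\Delta_h$, each integer
can therefore be used at most twice. This leads to an energy problem for
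measures of density at most $2$, of the kind introduced by Rakhmanov
\cite{Ra} for discrete orthogonal polynomials. We will write down the
measure that we need, and verify its properties directly.

Let $(e_1,e_2,e_3)=(3,-2,-1)$ and $c_i=q_i+q_i^{-1}-s$, so that
$(c_1,c_2,c_3)=(\nu,0,\kappa)$. Our parameters satisfy
\begin{equation}\label{relations}
\sum e_i=0,\qquad\sum e_iq_i=-\eta,\qquad\sum e_ic_i=-\theta,\qquad
\prod q_i^{e_i}=\frac14.
\end{equation}
For real $x$ define
\begin{equation*}
\varphi(x)=\theta-x\log4+\sum_{i=1}^3e_i(x+c_i)\log|x+c_i|.
\end{equation*}
Call $t$ a \emph{node} if it is a non-negative integer, or a half-integer
with $t\ge-K-\frac12$. By Stirling's formula and the reflection formula,
every node satisfies
\begin{equation}\label{stirling}
\log|T(t)|=-\theta n\log n+n\varphi(t/n)+O\left(\log(n+|t|)\right).
\end{equation}
We will use the substitution $x=s+z+z^{-1}$ with $|z|\le1$, under which
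\begin{equation}\label{factorization}
x+c_i=\frac{(z+q_i)(1+q_iz)}{q_iz}.
\end{equation}
Put $b_i=(z+q_i)/(1+q_iz)$ and
$\ell=\theta-2\eta-\sum e_ic_i\log q_i$. For a real measure $\mu$, write
$I(\mu)=\iint\log|x-y|\dd\mu(x)\dd\mu(y)$.

\begin{lemma}\label{potential}
There is a real measure $\mu_0$ on $[0,s+2]$ of total mass $\eta$, whose
density is bounded and equals $2$ on $(0,s-2)$, with the following property.
For all real $x$, the potential $U(x)=\int\log|x-y|\dd\mu_0(y)$ and the
function $g=2U+\varphi-\ell$ are given by
\begin{align}
U(x)&=-\eta-\eta\log|z|-\sum e_i(x+c_i)\log|1+q_iz|,\label{U}\\
g(x)&=(\theta-2\eta)\log|z|+\sum e_i(x+c_i)\log|b_i|.\label{g}
\end{align}
\end{lemma}
\begin{proof}
The function $F(x)=-\sum e_i\log(1+q_iz)$ is analytic outside $[0,s+2]$,
and equals $\eta/x+O(x^{-2})$ at infinity. It is bounded apart from a
logarithmic singularity at $x=0$, where $z=-1/q_2$. By Cauchy's formula
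$F(x)=\int\frac{\mathrm{d}\mu_0(y)}{x-y}$, where $\mu_0$ has the bounded
density $-\frac1\pi\operatorname{Im}F(y+i0)$ and mass $\eta$. On $(0,s-2)$
the number $1+q_2z$ is negative and is approached from below, while
$1+q_1z$ and $1+q_3z$ are positive. So the density there is $2$.

By Eq.~\eqref{relations} and Eq.~\eqref{factorization}, the function
$-\eta-\eta\log z-\sum e_i(x+c_i)\log(1+q_iz)$ has derivative $F(x)$ in the
upper half-plane, and equals $\eta\log x+o(1)$ at infinity. Hence it is
$\int\log(x-y)\dd\mu_0(y)$. Taking real parts on the boundary proves
Eq.~\eqref{U}. Substituting Eq.~\eqref{factorization} into $\varphi$ then
gives Eq.~\eqref{g}.
\end{proof}

\begin{lemma}\label{signs}
We have $g\ge0$ on $[0,s-2]$, $g=0$ on $[s-2,s+2]$, and $g\le0$ on
$[s+2,\infty)$. Furthermore, $g(x)<11.16$ for all $x\ge-\kappa$.
\end{lemma}
\begin{proof}
On $[s-2,s+2]$ we have $|z|=|b_i|=1$, so $g=0$. Elsewhere we use
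\begin{equation*}
g'(x)=2\operatorname{Re}F(x)+\varphi'(x)
=3\log|b_1|-2\log|b_2|-\log|b_3|,
\end{equation*}
where $z$ is real and $|b_1|,|b_3|\le1\le|b_2|$.

If $0<x<s-2$, then $-1<z<-1/q_2<-q_3$. The quotient $(|z|-q)/(1-q|z|)$
decreases with $q$, so $1/|b_2|\le|b_3|$. Hence $g'\le0$.

If $x>s+2$, then $0<z<1$. Let $\tau=\frac{1-z}{1+z}$. For $i=1,3$ we have
$-\log b_i=2\tanh^{-1}\left(\frac{1-q_i}{1+q_i}\tau\right)$, which is convex
for $0\le\tau\le1$. Thus $-\log b_1\ge\frac{18}{31}\tau$, and
$-\log b_3\le\tau\log(1/q_3)<1.3\tau$. Again $g'\le0$. This proves the sign
conditions, and shows that $g$ is non-increasing on $[0,\infty)$.

Finally let $-\kappa<x<0$, so that $-1/q_2<z<-q_3$. Both $b_1$ and $1/b_2$
are monotone in $z$, and their values at the endpoints show that
$|b_1|<\frac13$ and $|b_2|>2$. By Eq.~\eqref{factorization},
$x+\kappa\le|b_3|/q_3^2<14|b_3|$. Therefore
$g'(x)<\log\frac{0.13}{x+\kappa}$, and integration yields
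$g(x)\le g(-\kappa)+0.13$. Eq.~\eqref{g} gives
\begin{equation*}
g(-\kappa)=(\theta-2\eta)\log q_3
-3(\kappa-\nu)\log\frac{q_1-q_3}{1-q_1q_3}
+2\kappa\log\frac{q_2-q_3}{1-q_2q_3}=11.028\dots,
\end{equation*}
which completes the proof.
\end{proof}

\begin{lemma}\label{energy}
Let $\cE=\eta\ell-I(\mu_0)+2\int_0^{s-2}g(x)\dd x$. Then
\begin{equation}\label{energy closed form}
\begin{split}
\cE=&\ \eta\left(\kappa\log q_3-3\nu\log q_1\right)
-3\nu^2\log(1-q_1q_2)+\kappa^2\log(1-q_2q_3)\\
&-\frac32(\kappa-\nu)^2\log(1-q_1q_3)-\frac32\lambda.
\end{split}
\end{equation}
In particular, $\cE<-5.6696$.
\end{lemma}
\begin{proof}
Put $A=2\int_0^{s-2}g(x)\dd x$. By Lemmas \ref{potential} and \ref{signs},
\begin{equation}\label{first energy}
A=\int g\dd\mu_0=2I(\mu_0)+\int\varphi\dd\mu_0-\eta\ell.
\end{equation}
Integration by parts on $[0,s-2]$ gives $\int xg'(x)\dd\mu_0=-A$. We can
also compute this integral from the definition of $g$. The derivative $U'$
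is the principal value of $\int\frac{\mathrm{d}\mu_0(y)}{x-y}$, which
converges in $L^2$. Since $\frac x{x-y}+\frac y{y-x}=1$, we have
$2\int xU'(x)\dd\mu_0=\eta^2$. Moreover
$x\varphi'(x)=\varphi(x)-\theta-\sum e_ic_i\log(x+c_i)$. Hence
\begin{equation}\label{second energy}
-A=\lambda+\int\varphi\dd\mu_0-\sum e_ic_iU(-c_i).
\end{equation}
Subtracting Eq.~\eqref{second energy} from Eq.~\eqref{first energy}, we
obtain
\begin{equation*}
2\cE=\eta\ell-\lambda+3\nu U(-\nu)-\kappa U(-\kappa).
\end{equation*}
Eq.~\eqref{energy closed form} follows on putting $z=-q_1$ and $z=-q_3$ in
Eq.~\eqref{U}. To within $10^{-5}$, its five terms are
\begin{equation*}
-3.42997,\quad0.16155,\quad-1.67761,\quad0.60281,\quad-1.32646,
\end{equation*}
and these add up to $-5.66968$.
\end{proof}

\begin{theorem}\label{upper bound}
If $n$ is sufficiently large and $|\delta|\le He^{-11.2n}$, then
\begin{equation*}
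|\Delta_h|\le H^h\exp\left(\lambda n^2\log n-5.6696\,n^2\right).
\end{equation*}
\end{theorem}
\begin{proof}
For any two polynomials we have
\begin{equation*}
\begin{split}
\Lambda(PQ)=&\sum_{k=0}^\infty
\begin{pmatrix}P(k)&P'(k)\end{pmatrix}
\begin{pmatrix}\cD T(k)&bT(k)\\bT(k)&0\end{pmatrix}
\begin{pmatrix}Q(k)\\Q'(k)\end{pmatrix}\\
&-\frac{\sqrt3\,\delta}{2\pi}\sum_{t\in\frac12+\Z}T(t)P(t)Q(t).
\end{split}
\end{equation*}
This factors our Hankel matrix as $Y^{\mathsf T}GY$. Here $Y$ records the
values and derivatives of the monomials, and $G$ is block diagonal with one
block for each node. Put $\omega(t)=1$ at the integer nodes, and
$\omega(t)=e^{-11.2n}$ at the others. Since $T'(k)/T(k)=O(\log n)$, the
entries of the block at $t$ are $O(H\omega(t)|T(t)|\log n)$.

Apply the Cauchy--Binet formula to truncations of these sums, and pass to
the limit. In a non-zero minor of $G$, the rows and the columns lie over the
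same multiset $S=\{t_1,\dots,t_h\}$ of nodes. An integer occurs in $S$ at
most twice, and a half-integer at most once. Each $S$ accounts for at most
$4^h$ minors. The matching minors of $Y$ are partial derivatives of the
Vandermonde determinant, of order at most one in each variable. By Cauchy's
estimate on circles of radius $\frac12$, they are bounded by
$2^h\prod_{i<j}(|t_i-t_j|+1)$. Thus
\begin{equation}\label{heine}
|\Delta_h|\le H^he^{O(n\log n)}\sum_S\
\prod_{i,j}\left(|t_i-t_j|+1\right)\prod_i\omega(t_i)|T(t_i)|.
\end{equation}

Given $S$, let $\mu$ be the sum of the Lebesgue measures on the intervals
$[t_i/n,(t_i+1)/n]$. Its mass is $h/n=\eta$. For real $y$,
\begin{equation*}
\int_0^1\!\!\int_0^1\log|y+u-u'|\dd u\dd u'
\ge\log(|y|+1)-O\left(\frac1{|y|+1}\right).
\end{equation*}
A unit interval contains a bounded number of the $t_i$. Summing over
$y=t_i-t_j$ therefore gives
\begin{equation*}
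\sum_{i,j}\log\left(|t_i-t_j|+1\right)\le h^2\log n+n^2I(\mu)+O(n\log n).
\end{equation*}
A compactly supported real measure with bounded density and total mass zero
satisfies $I\le0$ \cite[Lemma I.1.8]{ST}. Applied to $\mu-\mu_0$, this says
that $I(\mu)\le2\int U\dd\mu-I(\mu_0)$. Because $\mu_0$ has bounded density,
$U$ varies by $O(n^{-1}\log n)$ on an interval of length $1/n$. Hence
\begin{equation*}
n^2I(\mu)\le2n\sum_iU(t_i/n)-n^2I(\mu_0)+O(n\log n).
\end{equation*}
Combining these estimates with Eq.~\eqref{stirling}, the term indexed by $S$
in Eq.~\eqref{heine} is at most
\begin{equation*}
\exp\left(\lambda n^2\log n+\left(\eta\ell-I(\mu_0)\right)n^2
+O(n\log n)\right)\prod_iX(t_i),
\end{equation*}
where $X(t)=\omega(t)e^{ng(t/n)}(n+|t|)^{C_1}$ for an absolute constant
$C_1$.

The restriction on multiplicities implies that
\begin{equation*}
\sum_S\prod_iX(t_i)\le\prod_{k=0}^\infty\left(1+X(k)\right)^2
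\prod_{k=-K}^\infty\left(1+X\left(k-\tfrac12\right)\right).
\end{equation*}
We have $g(x)=-x\log4+O(\log x)$ as $x\to\infty$. So all but $O(n)$ of the
factors together contribute $O(1)$. By Lemma \ref{signs} and continuity,
$g(t/n)<11.2$ at every node. Therefore the second product is
$e^{O(n\log n)}$. In the first product,
$\log(1+X(k))\le n\,g(k/n)_++O(\log n)$. By Lemma \ref{signs} and the
monotonicity of $g$, the logarithm of this product is at most
$2n^2\int_0^{s-2}g(x)\dd x+O(n\log n)$. Altogether,
\begin{equation*}
|\Delta_h|\le H^h\exp\left(\lambda n^2\log n+\cE n^2+O(n\log n)\right),
\end{equation*}
and Lemma \ref{energy} finishes the proof.
\end{proof}

\section{The linear independence measure, and irrationality measures for
$\m(1+x+y)$ and related constants}

We are now in a position to compare the two bounds.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n_1>0$ be an effective absolute constant such that Theorems
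\ref{lower bound} and \ref{upper bound} hold for $n\ge n_1$. Put
\begin{equation*}
n_0=n_1+12.1\log H,\qquad N=\lfloor\nu n_0\rfloor,\qquad
K=\lfloor\kappa n_0\rfloor.
\end{equation*}
By Theorem \ref{nonvanishing}, there is an integer $h$ with
$\eta n_0\le h<\eta n_0+3$ and $\Delta_h\ne0$. Let $n=h/\eta$. Then
$n_0\le n\le n_0+2$, and Eq.~\eqref{sizes} holds.

If $|\delta|\le He^{-11.2n}$, then Theorems \ref{lower bound} and
\ref{upper bound} give $h\log H\ge0.1449\,n^2$. This is impossible, because
$h\log H<\eta n^2/12.1<0.1445\,n^2$. Therefore
\begin{equation*}
|\delta|>He^{-11.2(n_0+2)}=e^{-11.2(n_1+2)}H^{-134.52}.
\end{equation*}
Finally, choose $(a,b,c)=(27r_1,-2r_2,-6r_0)$ in Eq.~\eqref{delta}. Then
$\delta=6\left(r_0+r_1\pi\sqrt3+r_2L(2,\chi)\right)$, and
Eq.~\eqref{main inequality} follows. The last assertion holds because
$L(1,\chi)=\pi\sqrt3/9$.
\end{proof}

Eq.~\eqref{measure for L} is the case $r_1=0$. Eq.~\eqref{measure for m} is
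contained in the next statement.

\begin{corollary}\label{mahler corollary}
Let $\xi=s_0+s_1\m(1+x+y)+s_2\sqrt3/\pi$, where $s_0,s_1,s_2$ are rational
and $s_1\ne0$. There is an effective constant $C_\xi>0$ such that
$|\xi-r/q|\ge C_\xi\,q^{-136}$ for all integers $r$ and $q\ge1$.
\end{corollary}
\begin{proof}
We may assume that $|\xi-r/q|\le1$, so that $|r|\le(|\xi|+1)q$. By
Eq.~\eqref{smyth},
\begin{equation*}
\pi\sqrt3\,(q\xi-r)=3qs_2+(qs_0-r)\pi\sqrt3+\frac94qs_1L(2,\chi).
\end{equation*}
Clear the fixed denominators, and apply Theorem \ref{main}.
\end{proof}

\begin{corollary}
Each of the following numbers is irrational, and has irrationality exponent
at most $136$:
\begin{enumerate}
\item the entropy of the $\Z^2$-action on the compact group dual to
$\Z[x^{\pm1},y^{\pm1}]/(1+x+y)$;
\item the spanning tree constant $1.6153\dots$ of the triangular lattice;
\item the volume of the figure-eight knot complement, divided by $\pi$;
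\item the areal Mahler measure of $1+x+y$, which is the mean of
$\log|1+x+y|$ over $|x|,|y|\le1$;
\item the normalized arcsine integral
$\frac1\pi\int_0^{1/2}\frac{\sin^{-1}(u)}u\dd u$.
\end{enumerate}
\end{corollary}
\begin{proof}
Write $\m=\m(1+x+y)$. The five numbers are equal to $\m$ \cite{LSW}, to
$5\m$ \cite{Wu}, to $2\m$ \cite{Mi}, to
$\m+\frac16-\frac{11\sqrt3}{16\pi}$ \cite{LR}, and to $\frac12\m$
\cite[Theorem 2.2]{Ro}, respectively. Now apply Corollary
\ref{mahler corollary}.
\end{proof}

\section{Conclusion}

The exponent $136$ reflects the narrow gap between Theorems
\ref{lower bound} and \ref{upper bound}, and a finer choice of $W$ should
lower it somewhat. Two natural problems are not settled by this argument.
The first is to add $\pi^2$ to the numbers in Eq.~\eqref{main inequality},
which would unite our result with that of \cite{CDT1}. The second is to find
an irrationality measure for $G/\pi$, where $G$ is Catalan's constant. For
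this one would need a series which does for the arctangent integral what
Lemma \ref{two sums} does for the arcsine integral.

\end{document}
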